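# Symmetric chain decompositions of Young's lattice in every large box

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L(m,n)$ be the lattice of partitions that fit in an $m\times n$ box. In the 1980 paper in which he solved the problem of Erdős and Moser, Stanley asked whether $L(m,n)$ can be partitioned into symmetric chains. The published cases are those with $\min(m,n)\le 6$. We prove that such a partition exists whenever $m$ and $n$ both exceed an absolute constant, with no restriction on their ratio. The main step shows that, apart from boundedly many levels at each end, $L(m,n)$ satisfies the normalized matching inequality up to an additive error smaller than one.

## 1. Introduction

Let $L(m,n)$ be the set of sequences $n\ge\lambda_1\ge\dots\ge\lambda_m\ge0$ of integers, ordered componentwise. Its level $P_k$ consists of those with sum $k$. A chain is *symmetric* if it consists of one element from each of $P_k,P_{k+1},\dots,P_{mn-k}$, for some $k$.

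Erdős [Er1] solved the Littlewood–Offord problem by observing that subsets of positive numbers with a common sum form an antichain. Sperner's bound on antichains is in turn explained by the partition of the Boolean lattice into symmetric chains [BTK]. Erdős and Moser (see [Er2]) asked what happens when the summands are distinct. Sárközy and Szemerédi [SS] found the order of magnitude, and Stanley [St] found the exact answer. For subsets of a prescribed size the relevant poset is $L(m,n)$, because the $m$-subsets of $m+n$ distinct reals with a common sum form an antichain in it.

**Theorem 1.1** (Stanley). *No antichain of $L(m,n)$ is larger than a middle level.*

Stanley used the hard Lefschetz theorem, and Proctor [Pr] replaced it by representations of $\mathfrak{sl}_2$. Nguyen [Ng] gave an analytic treatment of the Erdős–Moser problem, which yields the asymptotic bound and its stability. None of these methods produces a chain partition. The assertion that $L(m,n)$ always has a symmetric chain decomposition is known as Stanley's conjecture.

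The conjecture was proved for $m\le4$ by Rieß, Lindström and West [Ri, Li, We], and for $m=5,6$ by Wen [W1, W2] with computer assistance. O'Hara [OH] constructed symmetric chains for the order in which any two elements of different rank are comparable. See [Dh, DST, Do] for other approaches. We prove the following.

**Theorem 1.2.** *There is an absolute constant $m_0$ such that $L(m,n)$ has a symmetric chain decomposition for all $m,n\ge m_0$.*

The constant is very large, and we do not treat $7\le\min(m,n)<m_0$. Since the ratio $n/m$ is unrestricted, the theorem can be iterated.

**Corollary 1.3.** *If $n_1,\dots,n_r\ge m_0$, then the Bruhat order on $S_{n_1+\dots+n_r}/(S_{n_1}\times\dots\times S_{n_r})$ has a symmetric chain decomposition.*

Indeed, parabolic factorization gives a bijection from $\prod_{i\ge 2}L(n_i,n_1+\dots+n_{i-1})$ onto this poset that preserves rank and order. Symmetric chain decompositions pass to products [BTK].

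Let $G$ be the bipartite graph of the order between $P_k$ and $P_{k+1}$, and let $N(V)$ denote the neighbourhood of $V$ in $G$. Write $\mu(V)$ for the density of $V$ in its level. Anderson [An] and Griggs [Gr] showed that the normalized matching property $\mu(N(V))\ge\mu(V)$ would suffice for Theorem 1.2. It fails in $L(m,n)$, since some elements have a single upper neighbour. We show that it only just fails.

**Theorem 1.4.** *Let $m\le n$ and $k<mn/2$, with $m$ and $k$ sufficiently large. Then every $Y\subset P_{k+1}$ satisfies*
$$|N(Y)|\ge \frac{|P_k|}{|P_{k+1}|}\,|Y|-k^{-1/3}.$$

**Theorem 1.5.** *Let $k$ be sufficiently large and $k<m\le n$. If $V$ is a subset of $P_k$ or of $P_{k+1}$ with density $0<\beta\le3/5$, then*
$$\mu(N(V))\ge\beta\Big(1+\frac ck\min\big(\log\tfrac1\beta,\ \log^{10}k\big)\Big),$$
*where $c>0$ is absolute.*

The proof of Theorem 1.2 has two parts. In the first (Sections 3–5) we prove Theorems 1.4 and 1.5, by constructing an almost uniform flow on $G$ and absorbing its error with isoperimetric inequalities. In the second (Section 6) we grow the chains outward from the middle, as in [An, Gr]. The surplus in Theorem 1.5 lets us decide which chains become the longest, and this takes care of the extreme levels.

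Some ingredients come from elsewhere. The weights in Section 4 adapt Gärtner's Hopf–Cole transform for the exclusion process [Ga]. Section 3 combines path counting in the manner of [JS] with isoperimetry for the normal cones of a polytope, an idea used for polytope diameters in [BDEHN]. Standard tools are stated in Appendix B.

## 2. Preliminary setting

In Sections 2–5 we assume $m\le n$ and $k<mn/2$, and we put
$$a=\min(m,\sqrt k),\qquad s=k/a .$$
Thus $a\le s\le n$, and we assume that $a$ is large. Since $s/a$ is unrestricted, we may lose powers of $\log a$ but not of $\log s$.

The letters $c,C$ and the symbol $\asymp$ refer to positive absolute constants. Fix a constant $A\ge20$. We write $U\lesssim U'$, or $U=\tilde O(U')$, if $|U|\le U'\log^{O_A(1)}a$. Harmless roundings are omitted.

*Words.* Encode $\lambda$ by the binary word $(\eta_i)_{-m<i\le n}$ with ones at the sites $\lambda_r-r+1$. The part attached to a one is the number of zeros on its left. An edge of $G$ *at site $i$* moves a one from $i$ to $i+1$. A vertex of $G$ has at most $2a$ distinct parts. It has at most $a+1$ ones at positive sites, and equally many zeros at the other sites.

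*The window.* Put $m'=\min(m,a\log^Aa)$, $n'=\min(n,s\log^Aa)$ and $I=(-m',n']$. The *far letters* of a word are its ones to the right of $I$ and its zeros to the left of $I$. Their sites satisfy $|i|\ge s\log^Aa$, because $m'<m$ forces $a=s$. Let $\Delta$ be the sum of $|i|$ over these sites.

A *fibre* is the subgraph of $G$ induced by the words with prescribed far letters. The *central* fibre has $\Delta=0$ and consists of two levels of $L(m',n')$.

A *run* is a maximal block of ones inside $I$, and its last site is its *head*. Let $d(i)$ be the distance from $i$ to the complement of $I$. Put $\omega_i=d(i)/k$, and give weight $\omega_i$ to each edge of a fibre at site $i$. For a set $S$ of vertices in a fibre, $\partial S$ is its edge boundary in that fibre.

A one in $I$ is *crowded* if there is another one in $I$ within distance $3$. Let $\Gamma(z)$ be the sum of $\omega_i$ over the crowded ones of $z$, so that $\Gamma(z)\lesssim1$. Weights are extended additively to sets.

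*A product measure.* By convexity there are $0<q<1$ and an affine function $\xi_i$ of slope $\log q$ such that $\rho_i=e^{\xi_i}/(1+e^{\xi_i})$ satisfies
$$\sum_{i\in I}(\rho_i-1_{i\le0})=0,\qquad \sum_{i\in I}i(\rho_i-1_{i\le0})=k. \tag{1}$$
Put $\sigma_i=\rho_i(1-\rho_i)$.

**Lemma 2.1.** *We have $\min(|I|,(1-q)^{-1})\asymp s$ and $\sigma_i\asymp(a/s)q^{|i|}$. Moreover $\rho_i\asymp a/s$ for $i\le3s$, and $1-\rho_i\asymp1$ for $i\ge0$.*

*Proof.* From (1), $k=\sum_{i<j}(1-\rho_i)\rho_j+\frac12\sum\sigma_i$. Since $k$ is large, $q\ge1/2$. Let $s'=\min(|I|,(1-q)^{-1})$. As $m'\le n'$, the function $\xi$ is negative at the right end of $I$.

If $\xi$ changes sign, (1) shows that it does so within $O(s')$ of $0$, that $m'\ge cs'$, and that $k\asymp s'^2$. Hence $a\asymp s\asymp s'$.

Otherwise $\rho_i\asymp\rho^*q^{i+m'}$, where $\rho^*=\max\rho_i$. Then $m'\asymp\rho^*s'$ and $k\asymp\rho^*s'^2$, so $a\asymp m'$, $s\asymp s'$ and $q^{m'}\asymp1$. The claims follow in both cases. ∎

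A word is *good* if it has at least $a/\log^{15A}a$ heads $i$ with $d(i)\ge s/\log^{15A}a$. Our estimates for good words hold equally for words at bounded distance from them in a fibre, and we use this without comment.

A word is *typical* if the following holds for every subinterval of $I$ and every pattern of length at most $9$ that contains a one: the number of occurrences of the pattern in the subinterval is within $a^{4/5}$ of its expectation for independent letters with means $\rho_i$. Typical words are good, by Lemma 2.1.

## 3. Isoperimetry between two levels

**Lemma 3.1.** *Let $S=X\cup Y$, with $X\subset P_k$ and $Y\subset P_{k+1}$, be a set of good words in a fibre with $\Delta\le a^{1/5}s$.*

1. *The number of atypical words in $Y$ is $\lesssim a^{-2/3}(|Y|+k\,\omega(\partial S))$.*
2. *If $X$ contains at most $2/3$ of the good words of rank $k$ in the fibre, then $|X|\lesssim k\,\omega(\partial S)$.*
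3. *If in addition $k<m$ and $\Delta=0$, then $|X|\log(1/\mu(X))\lesssim k\,\omega(\partial S)$.*

*Proof.* **Step 1: a random word.** On the fibre, the number of ones in $I$ is fixed and the rank is an affine function of the letters. Let $\mathcal K$ be the polytope of points $x\in[0,1]^I$ with that coordinate sum and with rank $k+\frac12$. Each vertex of $\mathcal K$ has exactly two fractional coordinates $u<u'$, and they sum to $1$.

Such a vertex lies between two words, which read $1w0$ and $0w1$ on $[u,u']$. Join them by the saturated chain
$$1w0\to01w\to0w1,$$
first carrying the zero to the left and then carrying the one to the right. *Round* the vertex to the element of rank $k$ on this chain. (For part 1 use the element of rank $k+1$; the estimates are the same.)

Let $\Lambda_i$, $i\in I$, be independent standard logistic variables. Let $z(\Lambda)$ be the rounding of the vertex minimizing $\Lambda\cdot x$. A vertex $x$ is the minimizer exactly when some affine function $\xi'$ equals $\Lambda$ at $u,u'$, lies above $\Lambda$ where $x_i=1$, and lies below $\Lambda$ where $x_i=0$.

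On the plane of affine functions, parametrized by intercept and slope, consider the measure
$$dW=e^{\xi'\cdot x}\prod_{i}(1+e^{\xi'_i})^{-1}d\xi' .$$
It does not depend on $x\in\mathcal K$. Call its total mass $W$. Write $\zeta=\xi'-\xi$, and let $\|\zeta\|$ be the supremum norm on $I$.

The logarithm of the density is concave. Its derivative at $\xi$ in direction $\zeta$ is $\zeta\cdot(x-\rho)\lesssim a^{1/5}\|\zeta\|$. Within distance $1$ of $\xi$, its second derivative in that direction has size $\asymp\sum\sigma_i\zeta_i^2\gtrsim a\|\zeta\|^2$. Hence almost all the mass has $\|\zeta\|\le1$, and $\int e^{4\|\zeta\|}dW\le CW$.

Put $\phi_u=\rho_u^{1-x_u}(1-\rho_u)^{x_u}$. Its logarithm is $1$-Lipschitz in $\xi_u$. Changing variables from $(\Lambda_u,\Lambda_{u'})$ to $\xi'$ gives
$$\mathbf P(x\text{ is the minimizer})\asymp W(u'-u)\phi_u\phi_{u'}\asymp W(u'-u)\rho_u(1-\rho_{u'})q^{R}, \tag{2}$$
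where $R$ is the number of steps from the rounding to the top of its chain.

**Step 2: the law of $z(\Lambda)$.** A vertex that rounds to a given $z$ is determined by $u$, $u'$ and the block of equal letters containing the carried letter. There are $\lesssim as^2$ choices, so (2) gives $\mathbf P(z)\lesssim Wk^2$.

Conversely, let $z$ be good, put $s_1=\frac12s/\log^{15A}a$, and let $p$ be one of the heads in the definition. Choose $u'$ among the $s_1$ sites after $\max(p,0)$. If $p\le3s$, choose $u$ among the $s_1$ sites before $p$. Otherwise let $u$ be one of the at least $s$ zeros in $(0,3s]$.

If $z_u=0$, regard the one at $p$ as the carried letter. If $z_u=1$, regard the zero at $p+1$ as the carried letter. In both cases $R=O(s)$. This gives $\gtrsim as^2$ vertices, each of probability $\gtrsim Wa$. Hence
$$\mathbf P(z)\lesssim Wk^2\ \text{ for all } z,\qquad \mathbf P(z)\gtrsim Wk^2\ \text{ for good } z. \tag{3}$$

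**Step 3: the boundary.** Let $g=1_S(z(\Lambda))$ and $\mathcal I=\sum_i\int|\partial_ig|\,d\mathbf P$. We claim that
$$\mathcal I\lesssim Wk^3\,\omega(\partial S). \tag{4}$$

The function $g$ can jump only across the wall between the cones of two adjacent vertices. The corresponding edge of $\mathcal K$ has three fractional sites $u_1<u_2<u_3$, of total mass $1$ or $2$. As in (2), the wall contributes at most $C W|I|\phi_{u_1}\phi_{u_2}\phi_{u_3}\lesssim Wa$ to $\mathcal I$.

Let $w$ be the word left on $I$ after deleting the three sites. Both roundings arise from $w$ by inserting the same three letters at positions in $[u_1,u_3]$. In each rounding two of these letters are *parked*, meaning within distance $1$ of one of the $u_i$.

Insert the letters in a fixed order. The *coordinate* of an inserted one is the number of zeros on its left, and that of an inserted zero is the number of ones on its right. An insertion adds a row or a column of that length to the diagram. So it is injective for a fixed coordinate, is monotone in the word and in the coordinate, and raises the rank by the coordinate.

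The two roundings thus give two triples of coordinates with equal sums. Join them by two segments, monotone in each coordinate. On the first segment one coordinate rests at its initial value, and on the second one rests at its final value. The other two coordinates take alternate unit steps in opposite directions. This is a path in the fibre, using only sites within $O(1)$ of $[u_1,u_3]$.

Fix $u_1,u_2,u_3$ and an edge of the fibre on such a path. Up to $O(1)$ choices, the edge determines the coordinate of the letter it moves, and also the coordinates of the parked letters at both ends of the path. Either the resting letter is parked at the relevant end, or both moving letters are, in which case the sum of their coordinates is known. In both cases a second coordinate is known up to $O(1)$. The third is within $O(1)$ of a row or column length of the current word, so it has $\lesssim a$ possible values. The coordinates then determine $w$.

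An edge at site $i$ is compatible with $\lesssim s^2d(i)$ triples. Its total charge is therefore $\lesssim Wa\cdot a\cdot s^2d(i)=Wk^3\omega_i$. If $g$ jumps across a wall, the path meets $\partial S$. This proves (4).

**Step 4: typicality.** Let $x^0_i=1_{\Lambda_i\le\xi_i}$. Let $\mathcal G$ be the event that, on every subinterval of $I$, the following counts are within $a^{2/3}$ of their means:

- the pattern counts of $x^0$ in the definition of typicality;
- for every $0<\epsilon\le1$, the number of $i$ with $\Lambda_i-\xi_i\in(0,\epsilon]$, and the number with $\Lambda_i-\xi_i\in[-\epsilon,0]$.

All means are $\lesssim a$, and by monotonicity only $a^{O(1)}$ counts need be checked. Split the occurrences of a pattern according to their position modulo $9$. Bernstein's inequality then gives $\mathbf P(\mathcal G^c)\le a^{-10}$.

Suppose $\Lambda$ differs from a point of $\mathcal G$ in at most $a^{2/3}$ coordinates. Let $x$ be the minimizer and $\xi+\zeta$ its affine function. Summation by parts gives
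$$\sum_i\zeta_i(x_i-x_i^0)\lesssim a^{2/3}\|\zeta\|,$$
and every term on the left is nonnegative. On some subinterval of $[0,s]$ of length $\asymp s$, the function $\zeta$ has constant sign and $|\zeta_i|\gtrsim\|\zeta\|$. The second family of counts therefore forces $\|\zeta\|\lesssim a^{-1/3}$. Hence $x$ and $x^0$ differ in $\lesssim a^{2/3}$ places. Rounding changes each pattern count by $O(1)$, so $z(\Lambda)$ is typical.

**Conclusion.** We apply Lemma B.1. Let $\psi=\min(1,a^{-2/3}\operatorname{dist}(\Lambda,\mathcal G))$, with Hamming distance. Then
$$\mathbf P(g=1,\ z\text{ atypical})\le\mathbf E g\psi\le a^{-10}\mathbf Eg+Ca^{-2/3}\mathcal I .$$
With (3) and (4), this is part 1.

Good words have total probability $1-o(1)$. Under the hypothesis of part 2, (3) therefore gives $\mathbf P(g=0)\gtrsim1$. Part 2 now follows from $\operatorname{Var}g\le C\mathcal I$.

If $k<m$ then $a=s$ and $\xi_i\lesssim1$. So (4) also holds for the weighted quantity $\mathcal I'$ of Lemma B.1. Good words of the central fibre have density $1-o(1)$ by Lemma B.2, so $\mathbf Eg\lesssim\mu(X)$. The entropy inequality of Lemma B.1, together with part 2, gives part 3. ∎

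When $s$ is much larger than $a$, crowded ones are rare but cause large errors. The next lemma controls them.

**Lemma 3.2.** *Let $S$ be a set of good words in any fibre, and let $V$ be its intersection with either level. Then*
$$\Gamma(V)\lesssim a^{3/2}|V|/s+a\,\omega(\partial S).$$

*Proof.* We may assume $s\ge a^{3/2}$. Take $z\in V$, a crowded one at $p$, and a partner within distance $3$ of it. Take also one of the $\gtrsim a$ other heads $h$ with $d(h)\gtrsim s$. Alternately carry the one at $p$ towards the middle of $I$ and the one at $h$ in the opposite direction, for $T$ steps each. Since $I$ contains $\lesssim a$ ones, we can choose $T\gtrsim s$ so that every edge on this path has weight $\gtrsim\omega_p$.

In the multiset of parts, the path changes two parts by $\pm t$ and fixes the rest. Given a vertex on the path, the two moving parts and the partner determine the path up to $O(1)$ choices. So a vertex lies on $\lesssim a^3$ paths, and an edge on $\lesssim a^2$ paths.

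Each path either meets $\partial S$ or contains $T$ vertices of $V$, counted with multiplicity. Summing with weights $\omega_p\lesssim1/a$ gives $a\Gamma(V)\lesssim a^2\omega(\partial S)+a^2|V|/T$. ∎

For Theorem 1.5 we need an inequality with no logarithmic loss. Let $k<m$, so $a=s=\sqrt k$. Write $\lambda'_j$ for the number of parts that are at least $j$. Call $\lambda$ *nice* if it has at least $c_0s$ distinct parts, $\lambda'_j\ge c_0s\log(s/j)$ for $1\le j\le s$, and $\lambda_1,\lambda_1'\le n'/2$. Here $c_0$ is the constant of Lemma B.2. Nice partitions are good.

**Lemma 3.3.** *Let $k<m$. Let $S$ consist of nice partitions and neighbours of such, and suppose $X=S\cap P_k$ has density at most $2/3$. Then*
$$|X|\log\frac1{\mu(X)}\le C\sum_{e\in\partial S}(s+|i(e)|),$$
*where $i(e)$ is the site of $e$.*

*Proof.* Let $E_1,\dots,E_k$ be independent standard exponentials. Consider the partition with $\lfloor E_i/(\beta i)\rfloor$ parts equal to $i$. As $\beta$ decreases, parts arrive one at a time. Let $w$ be the last partition of size at most $k$, and let $z$ be $w$ together with a part $j=k-|w|$.

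The measure $dW=e^{-\beta k}\prod_{i\le k}(1-e^{-\beta i})\,d\beta$ is log-concave. All but a fraction $e^{-cs}$ of its mass $W$ has $\beta\asymp1/s$. The remaining range is negligible in each integral below.

If $f_i$ are the multiplicities of $w$, the probability of $w$ with next part $i>j$ is
$$\int\frac{i(f_i+1)e^{-\beta(i-j)}}{1-e^{-\beta i}}\,dW .$$
For a partition $z$ of $k$ with multiplicities $f_i$, and for $j\ge1$, put
$$\alpha(j)=\sum_{i\ge j}e^{-c(i-j)/s}\Big(1+\frac is\Big)\Big(\frac si+f_i+1\Big)\le C\Big(s+j+s\log_+\frac sj+z_j'\Big).$$
Set $\alpha(0)=\alpha(1)$. The sum of $\alpha(j)$ over the distinct parts of $z$, including $0$, is at most $Cs^2$. Hence $\mathbf P(z)\le CWs^3$. Also $\mathbf P(z)\ge cWs^3$ if $z$ has at least $c_0s/2$ distinct parts. Almost all partitions do, so $Ws^3\asymp1/|P_k|$.

The partition $z$ jumps only when two parts $i,i'$ arrive simultaneously at some $w$ with $0\le D=k-|w|<i+i'$. Put $g=1_S(z)$. The contribution of this wall to $\mathcal I'$ in the direction $E_i$ is at most
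$$\int\frac{1+\beta i(f_i+1)}{1-e^{-\beta i}}\cdot\frac{i'(f_{i'}+1)}{1-e^{-\beta i'}}\;e^{-\beta(i+i'-D)}\,dW .$$
The two values of $z$ are joined by a path through partitions $w\cup\{j,j'\}$ with $j\le i$, $j'\le i'$ and $j+j'\in\{D,D+1\}$. On this path $i+i'-D\ge(i-j)+(i'-j')$.

An edge that raises a part from $j$ to $j+1$ is therefore charged at most
$$CWs\,\alpha(j+1)\sum_{j'}\alpha(j')\le C\alpha(j+1)/|P_k|.$$
Its site is $j-z'_{j+1}$, and $jz_{j+1}'\le k$. For edges of $\partial S$, niceness then gives $\alpha(j+1)\le C(s+|i(e)|)$. Lemma B.1 completes the proof. ∎

## 4. An almost uniform flow

For a weighting $J$ of the edges of a fibre, let $J^+(x)$ be the weight leaving $x\in P_k$. Let $J^-(y)$ be the weight entering $y\in P_{k+1}$.

**Lemma 4.1.** *There are a number $r=q+\tilde O(1/k)$ and an edge weighting $J$ with the following properties at all good words. First, $J^+=1$. Second, an edge $e$ at site $i$ satisfies*
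$$J(e)\ge c\,\frac{\min(d(i),s)\,(s+|i|)}{ks}\gtrsim\omega_i .\tag{5}$$
*Third, $J^-(y)=r-D(y)+E(y)$, where $D(y)\asymp\Delta/(ks)$ and*
$$E(y)\lesssim a^{-3}\Gamma(y)+k^{-1}\big(a^{-1/10}+1_{y\text{ atypical}}\big).$$

*Proof.* **Step 1: rates.** All sums and products are over $I$. Put
$$\kappa_i=\frac{1+e^{\xi_i}}{1+e^{\xi_{i-1}}},\qquad w_i=\sigma_i\prod_{l\le i}\kappa_lq^{-\eta_l},\qquad \bar\imath=\frac{\sum iw_i}{\sum w_i},$$
$$v_i=\frac{\sum_{u>i}(u-\bar\imath)w_u}{\kappa_{i+1}w_{i+1}}=\frac{\sum_{l\le i<u}(u-l)w_lw_u}{\kappa_{i+1}w_{i+1}\sum w_l}.$$
Set $v_{-m'}=v_{n'}=0$.

The partial sums of $\eta$ and $\rho$ differ by $O(a)$, and $\log\kappa_l/\log q$ lies between $\rho_l$ and $\rho_{l-1}$. So $w_i\asymp\sigma_i$. By Lemma 2.1, $\bar\imath=O(s)$ and
$$v_i\asymp\min(d(i),s)(s+|i|)\qquad(-m'<i<n').$$

Since $\kappa_{i+1}w_{i+1}=q^{1-\eta_{i+1}}w_i$, we have
$$\kappa_iv_{i-1}=i-\bar\imath+q^{1-\eta_{i+1}}v_i. \tag{6}$$
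Checking the two values of $\eta_{i+1}$ gives
$$q\eta_i(1-\eta_{i+1})-(1-\eta_i)\eta_{i+1}=q^{1-\eta_{i+1}}(\eta_i-\rho_i)-\kappa_{i+1}(\eta_{i+1}-\rho_{i+1}).$$
Multiply by $v_i$, sum, and use (6) and (1). For a word of rank $k+1$ we obtain
$$\sum_{\text{runs }[p,h]}(v_{p-1}-qv_h)=\sum_i(i-\bar\imath)(\eta_i-\rho_i)=1-\sum_{\text{far }i}|i-\bar\imath|. \tag{7}$$

A move at site $l$ changes only $w_l$, by a factor $q^{\pm1}$. The derivative of $\sum_{u>i}(u-\bar\imath)w_u$ with respect to $w_l$ is
$$(l-\bar\imath)\Big(1_{l>i}-\sum_{u>i}w_u\Big/\sum_u w_u\Big). \tag{8}$$
Since $w_i\asymp\sigma_i$ and $\sigma$ is unimodal, the move changes $v_{l-1}$ by $\lesssim s$ and every other $v_i$ by $\lesssim1$. Also $v_i-v_{i-1}\lesssim s$, by (6).

**Step 2: the flow.** Let $H$ be a set of ones of a word that contains all its heads. Put $Z(H)=\sum_{p\in H}v_p$. Let $B(H)$ be the sum of $v_pv_{p-1}$ over those $p\in H$ for which $p-1$ is a one in $I\setminus H$. Write $Z,B$ for the values on the set of heads. For good words,
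$$as^2\lesssim Z\le Cas^2,\qquad B\lesssim as^4 .$$
The upper bound on $Z$ holds because the sum of $|p|$ over all heads is $O(k)$.

Let $F(Z,B)=Z^{-1}+BZ^{-3}$. Suppose the edge $e$ moves the head $p$ of its lower word $x$. Let $H_e$ consist of the heads of $x$, together with $p-1$ if that is a one in $I$. With all quantities computed in $x$, define
$$\tilde J(e)=v_pF(Z(H_e),B(H_e)),\qquad J(e)=\tilde J(e)/\tilde J^+(x).$$
The same formula defines $\tilde J^+$ on level $k+1$.

For $v,\,Z'-Z\lesssim s^2$ and $B'-B\lesssim s^4$, write
$$vF(Z',B')=vF(Z,B)-v(Z'-Z)/Z^2+R. \tag{9}$$
Then $R\lesssim a^{-3}$. If each of $v$, $Z'-Z$, $B'-B$, $Z$, $B$ changes by at most $\epsilon$ times its stated bound, then $R$ changes by $\lesssim\epsilon a^{-3}$.

Over the edges leaving $x$ we have $\sum v_p(Z(H_e)-Z)=B$. So (9) gives $\tilde J^+(x)=1+\sum R$, and runs of length one have $R=0$. In particular (5) holds.

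Now compare $\tilde J^+$ at the two ends of an edge $xy$. In general $O(1)$ of the terms $R$ change arbitrarily, and the others change with $\epsilon\lesssim1/a$. The difference is then $\lesssim a^{-3}$. If the moved one is not crowded in $y$, every nonzero term changes with $\epsilon\lesssim1/k$. Therefore
$$J^-(y)=\tilde J^-(y)/\tilde J^+(y)+\tilde O\big(a^{-3}\Gamma(y)+a^{-2}/k\big). \tag{10}$$

**Step 3: entering and leaving a run.** Each run $[p,h]$ of $y$ has an entering edge, which moved a one from $p-1$ to $p$. It also has a leaving edge, which moves $h$. (At the ends of $I$ the missing edge has rate zero.) For the entering edge, $H_e$ corresponds to the heads of $y$ together with $p$. The two values of $Z(H_e)-Z$ are thus
$$v_p1_{h>p}+\zeta_p\qquad\text{and}\qquad v_{h-1}1_{h>p}.$$
Here $\zeta_p\lesssim s$ is $v_{p-1}-v_p$ plus the total change in the relevant rates when the move is undone. The two values of $B(H_e)$ differ by $\lesssim s^3$.

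Apply (9) to both edges, with the values $Z,B$ of $y$. The two remainders differ by $\lesssim a^{-3}(h-p+1)/s$. Let $\delta_p\lesssim1$ be the change in $v_{p-1}$ when the move is undone. We get
$$\tilde J^-(y)-q\tilde J^+(y)=F(Z,B)\sum_{\text{runs}}(v_{p-1}-qv_h)+\mathcal E(y)+\tilde O\Big(\frac1{ak}\Big), \tag{11}$$
where
$$\mathcal E(y)=\frac1Z\sum_{\text{runs}}\delta_p-\frac1{Z^2}\sum_{\text{runs}}\Big(v_{p-1}\zeta_p+1_{h>p}(v_{p-1}v_p-qv_{h-1}v_h)\Big).$$

**Step 4: $\mathcal E$ is nearly constant.** Consider a function $f(y,p)$ of a good word $y$ and the site $p$ of one of its ones. Call it *regular of size $M$* if $f\lesssim M$ and
$$f(y,p)-f(y',p')\lesssim a^{-1/10}M$$
whenever $y,y'$ are typical, $|p-p'|\le a^{-1/10}s$, and the letters within distance $4$ of $p$ and $p'$ agree. Products of regular functions are regular.

Summing a regular function over the ones of $y$, or over those on one side of a given site, gives a regular function of size $aM$. To see this, cut $I$ into intervals of length $a^{-1/10}s$ and use the pattern counts.

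For typical words, the $w_i$ agree up to a factor $1+O(a^{-1/5})$, and $\log w_i$ changes by $O(1/s)$ from one site to the next. So $v_p$ is regular of size $s^2$. By (6), $v_p-v_{p-1}$ is regular of size $s$. By (8), $\delta_p$ and $\zeta_p$ are regular of sizes $1$ and $s$. Finally,
$$v_{p-1}v_p-qv_{h-1}v_h=(1-q)v_{h-1}v_h-\sum_{p\le i<h}v_i(v_{i+1}-v_{i-1}).$$
This is a sum, over the ones of the run, of regular functions of size $s^3$.

Hence $\mathcal E\lesssim1/k$ on good words, and $\mathcal E$ varies by $\lesssim a^{-1/10}/k$ on typical words. Typical words exist by Step 4 of Lemma 3.1. Fix one, $y_0$, and put $r=q+\mathcal E(y_0)$.

Now (7), (10) and (11) give $J^-(y)=r-D(y)+E(y)$ with $D(y)\asymp\Delta/Z$. Here $Z\le Cks$, and $Z\gtrsim ks$. So $D(y)\ge c\Delta/(ks)$ with $c$ absolute, while the matching upper bound holds up to a power of $\log a$. This is the sense in which the estimate for $D$ is asserted; we use only the lower bound and the fact that $D=0$ when $\Delta=0$. ∎

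Put $r_V=1/r$ if $V\subset P_k$, and $r_V=r$ if $V\subset P_{k+1}$. Put $\epsilon_0=a^{-1/20}/k$.

**Corollary 4.2.** *Let $V$ be a set of good words in one level of a fibre. If $V\subset P_{k+1}$, assume that the fibre is central. Let $V^*$ be the neighbourhood of $V$ in the fibre, and let $S=V\cup V^*$. Then*
$$|V^*|\ge\Big(r_V-\epsilon_0+\frac{c\Delta}{ks}\Big)|V|+\tfrac14J(\partial S)+a^{-4}\Gamma(V). \tag{12}$$

*Proof.* Write $S=X\cup Y$ as before. Then $\sum_{y\in Y}J^-(y)=|X|\pm J(\partial S)$, with the plus sign if $V=X$ and the minus sign if $V=Y$. If $\Delta\le a^{1/5}s$, then (5) and Lemmas 3.1(1) and 3.2 give
$$\sum_{y\in Y}|E(y)|\lesssim a^{-1/10}\big(|Y|/k+J(\partial S)\big).$$
If $\Delta>a^{1/5}s$, the term $1_{y\text{ atypical}}/k$ is absorbed by $D(y)$ instead. A further application of Lemma 3.2 pays for $a^{-4}\Gamma(V)$. ∎

## 5. Proof of Theorems 1.4 and 1.5

We must extend (12) to words that are not good. Say that $V$ *carries* a function $\phi$ if some nonnegative edge weighting sends at least $\phi(v)$ from each $v\in V$ and at most $1$ into each vertex of the other level. By the fractional form of Hall's theorem, this is equivalent to $|N(V')|\ge\phi(V')$ for all $V'\subset V$. Put $M=\log^2a$.

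**Lemma 5.1** (Gluing). *Let $\tau$ be a function on the level of $V$ that differs by at most $\theta\le1/100$ at any two vertices with a common neighbour. Suppose $V\cap\{\tau>0\}$ carries $\phi\le2$, and $V\cap\{\tau<M\}$ carries $\phi+10\theta$. Then $V$ carries $\phi-10\theta e^{-M}$. The loss occurs only within distance $2$ of $\{\tau<M\}$.*

*Proof.* Let
$$\chi=\big(\min(1,e^{-\tau})-e^{-M}\big)_+\big/(1-e^{-M}).$$
At $v$, mix the two flows with weights $1-\chi(v)$ and $\chi(v)$. The load at a neighbour $y$ of $v$ is at most $1$ plus the oscillation of $\chi$ on $N(y)$. This oscillation is at most $2\theta(\chi(v)+e^{-M})$. Divide the flow out of $v$ by $1$ plus the largest such oscillation. ∎

The same construction applies if the two flows are only known to send $\phi'(v)$ from some vertex $v$. It then sends at least $\phi'(v)-10\theta$ from $v$, and at least $\phi'(v)$ if $\tau(v)<-\theta$.

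The auxiliary flows come from the next lemma, whose proof is in Appendix A. Call a partition *stiff* if it has the form $(n^e,u+1,u^{m-e-1})$. Such a partition is the only upper neighbour of $(n^e,u^{m-e})$.

**Lemma 5.2.** *Take any box $L(m,n)$, any level, and $0\le j<j'\le n$. There is a flow that sends weight $1$ upward from each element having a part less than $j'$, with the following loads. If $y$ has $d$ parts in $[j,j')$, of which $b$ are distinct, then its load is at most*
$$1+\frac{C}{b+1}\,1_{j'\text{ is a part of }y}.$$
*We may subtract $c/b$ from this bound if $y$ is not stiff, $d\ge3$, and either $d\ge2b$ or $j$ is a part of $y$.*

If we average over $h$ consecutive values of $j'$, the middle term contributes at most $C(\log a)/h$, because it forms a harmonic sum. To find what a set carries, we divide the flow out of each vertex by the largest load among its neighbours.

**Lemma 5.3.** *Let $V$ lie in either level, and let $\phi=r_V+\gamma$ with $|\gamma|\le(\log^{15}a)/k$. Suppose the good words of $V$ carry $\phi+a^{-4}\Gamma$, where for $V\subset P_{k+1}$ only those in the central fibre are counted. Then*
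$$|N(V)|\ge(\phi-\epsilon_0)|V|-k^{-1/3}.$$
*The last term can be omitted if $k<m$.*

*Proof.* If $V\subset P_k$, put $P=\log a$. If $V\subset P_{k+1}$, put $P=20\log^Aa$ and, in Steps 1–3, restrict to the box $L(m',n')$. In that case we also replace each partition by its complement and write $n$ for $n'$, so that the flow goes upward.

Let $h=s/P$. In both cases every element has at least $a/P$ parts that are at most $n-5h$. In the first case this follows from $k<mn/2$. In the second it holds because, before complementing, at least $k/(2n')$ parts are at least $k/(2m')$.

Put $u=s/P^4$, $T_1=a/P^4$ and $T_2=a/P^5$. Let $\psi$ equal $1$ on $[2u,n-3h]$, vanish outside $[u,n-2h]$, and be linear in between. Put $\Psi(\lambda)=\sum_r\psi(\lambda_r)$. Let $b^*(\lambda)$ be the number of distinct parts in $[u,n-h]$. Neighbours of stiff partitions are ignored until Step 3.

**Step 1: the elements with $\Psi>T_1$.** If $b^*\ge a/P^{13}$, the word is good. Indeed, the heads attached to these parts are at distance at least $u$ from the ends of $I$. The only possible exceptions arise when $V\subset P_k$ and $n'<n$, from the at most $2a/\log^Aa$ parts exceeding $n'/2$.

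For the elements with $b^*<T_2$, use Lemma 5.2 with $j=u$, averaged over $j'\in(n-2h,n-h]$. At their neighbours, $d\ge T_1-1$ and $b\le T_2+1$. So these elements carry
$$1+c/T_2-CP^2/s\ge1+c'P^5/a .$$

Let $\delta(\lambda)$ be the $\ell^1$ distance from $\lambda$ to $\{b^*\ge T_2\}$. Suppose $b^*(\lambda)<a/P^{13}$. Then at most $T_2/2$ integers of $[u,n-h]$ lie within $P^8/5$ of a part of $\lambda$. Hence $\delta(\lambda)\ge T_2P^8/10>2aM$.

We can therefore glue with $\tau=M-\delta/a$ and $\theta=2/a$. The loss is at most $e^{-M}$. It occurs only at elements with at least $T_1$ parts in $[u,n-h]$, of which at most $T_2+2$ are distinct. These elements have $\Gamma\gtrsim1$, so the term $a^{-4}\Gamma$ pays for the loss. Thus $V\cap\{\Psi>T_1\}$ carries $\phi$.

**Step 2: the elements with $\Psi<2T_1$.** Use Lemma 5.2, averaged over $j'\in(n-4h,n-3h]$. Take $j=0$ with probability $1/2$, and otherwise take $j$ uniform in $[0,2u)$. Consider a neighbour $y$ with $b_0$ distinct parts below $2u$.

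If $b_0\le T_1$, the choice $j=0$ has $d\ge a/P-1$ and $b\le4T_1$, so it saves $c/T_1$. If $b_0>T_1$, at least $b_0-2$ choices of $j$ each save $c/b_0$, an average saving of $c'/u$.

In both cases the saving is at least $c'P^4/s$, while the loss is at most $CP^2/s$. So these elements carry $1+c''P^4/s$, whereas $\phi\le1+C/s$. Glue with $\tau=M(\Psi-T_1)/T_1$, for which $\theta\lesssim1/k$. The loss is $o(\epsilon_0)$.

**Step 3: stiff partitions.** If $V\subset P_k$, a stiff partition satisfies $e\le k/n$ and $(m-e)(n-u')=mn-k$ for some integer $u'$. If $V\subset P_{k+1}$, it corresponds to a rectangle of area $k+1$. By the divisor bound, only $k^{o(1)}$ elements have a stiff neighbour.

These elements have $\tau<-M$ in Step 1, and the auxiliary flows send $1-\tilde O(1/s)$ from them. By the remark after Lemma 5.1, their total deficit is at most $k^{o(1)}/s\le k^{-1/3}$.

Now let $k<m$. There are no stiff partitions in the upward case. In the downward case no part of a stiff partition equals any $j'$ used above, since the rectangle has width at least $k/m'>5h$. Its load is thus at most $1$. Its neighbours send $1-o(1/s)$, which exceeds $\phi$ by Lemma 2.1. So there is no deficit.

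**Step 4: long rows and columns.** Only the case $V\subset P_{k+1}$ remains, and we return to the original partitions. If the window is not the whole word, then $\phi\le1-c/s$ by Lemma 2.1.

Suppose $n'<n$. Apply Lemma 5.2 to complements, so that it lowers parts above a threshold, and average over thresholds in $[1,n'/4]$. The elements with $\lambda_1\ge n'/2$ then carry $1-C(\log a)/n'=1-o(1/s)$. Glue with $\tau=c_1(n'-\lambda_1)/s$, for a small constant $c_1$. This extends the conclusion from $L(m',n')$ to $L(m',n)$, at a cost $o(\epsilon_0)$. If $m'<m$, the conjugate argument extends it to $L(m,n)$. ∎

*Proof of Theorem 1.4.* Distinct fibres are disjoint. So (12) gives the hypothesis of Lemma 5.3 for every $V$, with $\gamma=-\epsilon_0$. Apply the lemma to the two full levels, each of which has more than $k^2$ elements. This gives
$$r=|P_k|/|P_{k+1}|+O(\epsilon_0). \tag{13}$$

Call $V$ *light* if $V\cup N(V)$ contains at most $2/3$ of the good words of rank $k$ in the central fibre. Subsets of light sets are light. For light $V$, we may take some $\gamma\gtrsim1/k$ in Lemma 5.3. In the central fibre this comes from (5), (12) and Lemma 3.1(2). In the other fibres it comes from $\Delta\ge s\log^Aa$.

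This gain exceeds the error in (13). So for light $V$ the normalized matching inequality holds with additive error $k^{-1/3}$. For any $Y\subset P_{k+1}$, either $Y$ or $X=P_k\setminus N(Y)$ is light. In the second case use $N(X)\subset P_{k+1}\setminus Y$. ∎

*Proof of Theorem 1.5.* First take $A=20$. By Lemma 3.1(3), there is an absolute constant $A_1\ge20$ such that every $V$ of density at most $\exp(-\log^{A_1}a)$ satisfies the hypothesis of Lemma 5.3 with $\gamma=(\log^{15}a)/k$. Noncentral fibres are again covered by the term $\Delta$. Together with (13), this proves the theorem for such $V$.

For larger $V$, take $A=A_1+1$. By Lemma B.2, discarding the partitions that are not nice removes a fraction $o(1/k)$ of $V$. We may assume $\mu(N(V))\le1.1\beta$. Then Lemma 3.3 and (5) give $J(\partial S)\ge(c/k)|V|\log(1/\beta)$. Now apply (12) and (13). ∎

## 6. Proof of Theorem 1.2

We choose constants $k_0<k_1<k_2<k_3<m_0$, each sufficiently large in terms of the previous ones. Let $n\ge m\ge m_0$. Complementation identifies $P_{mn-k}$ with $P_k$, and the level sizes increase towards the middle [OH].

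### 6.1. Growing the chains

Suppose the levels from $k+1$ to $mn-k-1$ have been partitioned into symmetric chains. Let $\mathcal C$ be the set of longest chains. Their lower ends and their upper ends give two identifications of $\mathcal C$ with $P_{k+1}$. Matchings into $P_k$ therefore define two transversal matroids on $\mathcal C$. A common independent set of size $|P_k|$ extends the decomposition by one level at each end. We say that its chains *survive*.

Put $r_k=|P_k|/|P_{k+1}|\le1$. For $k\ge k_0$, Theorem 1.4 and the defect form of Hall's theorem show that every $U\subset\mathcal C$ has rank at least $r_k|U|-k^{-1/3}$ in both matroids. By Theorem B.3 there is a common independent set of size at least $|P_k|-2k^{-1/3}$, and hence of size $|P_k|$.

Start from the middle level, or from the perfect matching between the two middle levels that Theorem 1.4 provides. Extend in this way down to level $k_3$.

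Our aim is to reach level $k_0$ with every surviving chain joining an element to its complement. The remaining levels can then be attached using the injection that adds a box to the first row, together with its mirror image.

### 6.2. Prescribing some chains

**Lemma 6.1.** *Let $k_0\le k<m$. Let $R$ consist of $K\le k^{-3}|P_k|$ vertices from each level of $G$. Suppose that every ball of radius $\log^2k$ contains at most $b$ vertices of $R$, and that each vertex of $R$ has at least $b\log^3k$ distinct parts. Then $G-R$ has the normalized matching property.*

*Proof.* Otherwise one of the levels contains a violating set of density at most $0.55$. Let $V$ be a minimal one, and let $z\in R\cap N(V)$. Let $V_t$ be the part of $V$ within distance $t$ of $z$. We claim that $|V_t|>k^5$ for $t=\log^2k$.

If not, there is $1\le t\le\log^2k-2$ with $|V_{t+2}|\le2|V_t|$. The vertices of $V_t$ have degree at least $\frac12b\log^3k$. Viewing diagrams as sets of boxes embeds $G$ in a hypercube, where any $L$ vertices span at most $L\log_2L$ edges. Hence $|N(V_t)|\ge(b+5)|V_t|$.

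Deleting $V_{t+2}$ from $V$ removes all of $N(V_t)$ from $N(V)$. This includes more than $2|V_{t+2}|$ vertices outside $R$, which contradicts the choice of $V$. The claim follows.

By the claim, $|R\cap N(V)|\le bk^{-5}|V|\le k^{-4}|V|$. The surplus $c|V|/k$ in Theorem 1.5 covers both this loss and the change in the ratio of the level sizes. So $V$ is not a violating set. ∎

Put $K=\lceil|P_{k_1}|\exp(-\log^5k_1)\rceil$. Call a partition of $k$ *rich* if it contains a square of side $k^{1/3}$ and its $k^{1/10}$ largest parts are distinct. A *frame* is a set of $K$ rich partitions of one rank with distinct first parts. We order a frame by first part.

*Sparse paths.* By Theorem 1.5 there is a random saturated chain from level $k_1$ to level $k_2$ whose marginals are all uniform. Take $2K$ independent copies. Call a copy *spoiled* if, at some level $k$, it has fewer than $k^{1/3}$ distinct parts or is within distance $3\log^2k$ of another copy at that level. By Lemma B.2 this has probability at most
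$$\sum_{k\ge k_1}\Big(e^{-c\sqrt k}+2K\,k^{3\log^2k}/|P_k|\Big)<\frac1{10}.$$
If $k_2$ is large, then with probability near $1$ the top elements of the copies are rich and have distinct first parts. We can therefore fix $K$ unspoiled paths whose tops form a frame.

*Links.* Any frame of rank $k\ge k_2$ can be joined to any frame of rank $k^{10}$ by disjoint saturated chains that preserve the order of the frames. Indeed, every upper partition contains every lower one, and we fill the rows one after another, beginning with the first. The first parts remain strictly ordered, so the chains are disjoint. At least $k^{1/10}$ parts remain distinct throughout.

*Switches.* Let $e_1,e_2,e_3$ denote single boxes in the first three rows. Let $w$ be a partition of $k\ge k_2$ whose first $2k^{1/3}$ parts have gaps of at least $100K$. Add to $w$ the vectors in this table.

| rank $k$ | rank $k+1$ | rank $k+2$ | rank $k+3$ |
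|---|---|---|---|
| $e_1-e_3$ | $e_1$ | $e_1+e_2$ | $2e_1+e_2$ |
| $e_2-e_3$ | $e_2$ | $e_1+e_3$ | $e_1+2e_3$ |
| $e_3-e_1$ | $e_3$ | $e_2+e_3$ | $e_2+2e_3$ |

Follow the rows of the table in the first and last steps. The two middle columns form a hexagon. Its two perfect matchings transpose the first two rows and the last two rows, respectively.

Add $K-3$ paths $w+10j(e_1-e_2)+te_1$, $0\le t\le3$, for distinct $j$ with $0<|j|\le K$. We obtain $K$ disjoint paths between two frames. On any three chosen consecutive positions they perform either of the two adjacent transpositions, *using the same vertices in both cases*.

Two such switches in succession perform the identity or a $3$-cycle, as we wish. Consecutive $3$-cycles generate the alternating group. So finitely many switches, joined by links, realize every even permutation of the $K$ paths on a fixed vertex set. Link the tops of the sparse paths to the first of these switches. Let $k_3$ be the tenth power of the rank at which the last switch ends.

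*The red chains.* Choose at random $K$ of the chains that reach level $k_3$, and colour them red. Colour the others blue. By Lemma B.2, with positive probability the lower ends of the red chains form a frame, and so do the complements of their upper ends. Fix such a choice.

At each end, continue the red chains through a link, the switches and the sparse paths, down to level $k_1$. Lemma 6.1 applies to the red vertices, with $b=2K$ above level $k_2$ and $b=2$ below it. So the procedure of Section 6.1 extends the blue chains over the remaining vertices. We reach level $k_1$ with a red proportion $p\ge\exp(-\log^5k_1)$ among the survivors.

### 6.3. Making every survivor red

Let $k_0<k<k_1$, and write $\ell(\beta)=\min(\log\frac1\beta,\log^{10}k)$. Let $Y\subset P_{k+1}$ and $\beta=\min(\mu(Y),1-\mu(Y))$. Applying Theorem 1.5 to $Y$ or to $P_k\setminus N(Y)$ gives
$$\mu(N(Y))-\mu(Y)\ge c\beta\ell(\beta)/k. \tag{14}$$

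Suppose the current red proportion $p$ is less than $1$, and put $\alpha=\min(p,1-p)$. Consider the following function on $\mathcal C$:
$$f=r_k+\frac{c_2\ell(\alpha)}k\,(1_{\rm red}-p).$$
It has total $|P_k|$, and its values lie in $[0,1]$ because $1-r_k\asymp k^{-1/2}$. We have
$$|\mu({\rm red}\cap Y)-p\mu(Y)|\le\min(\alpha,\beta).$$
So if $c_2$ is small, (14) gives $f(Y)\le|N(Y)|$ for every $Y$, at both ends of the chains.

Thus $f$ lies in both base polytopes. By Theorem B.3 it is an average of common bases, and one of them has red proportion at least
$$p+c_2\ell(\alpha)\,p(1-p)/k .$$
Choose such a base at every step.

While $p\le1/2$ and $k\ge k_1^{1/2}$, each step multiplies $\log(1/p)$ by at most $1-c/k$. Since $k_1^{-c/2}\log^5k_1\to0$, we have $p\ge1/2$ by level $k_1^{1/2}$. From then on, each step multiplies $1-p$ by at most $1-c/k$. For $k_1$ large in terms of $k_0$, the blue proportion at level $k_0+1$ is less than $1/|P_{k_0+1}|$. So all survivors there are red. Extend once more, to level $k_0$.

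### 6.4. Setting the switches

By resetting the switches in the lower half, we can apply any even permutation to the lower tails of the red chains. No other chain is affected.

Permute the tails that reach level $k_0$ so that each of these chains joins an element to its complement. If this permutation is odd, also transpose two red tails that end at level $k_0+1$. Such tails exist because $|P_{k_0+1}|-|P_{k_0}|\ge2$.

We have exchanged only tails that end at the same level, so every chain is still symmetric. By Section 6.1 the decomposition extends to all of $L(m,n)$. ∎

## Appendix A. Proof of Lemma 5.2

Consider multisets $x_1\ge\dots\ge x_d$ of integers, with no bounds. A *block* is a maximal group of equal entries. A move raises the first entry of a block by $1$. For $d\ge3$, call $(u+1,u^{d-1})$ *special*.

**Lemma A.1.** *There is a translation-invariant flow with outflow $1$ and load at most $1$ everywhere. At a multiset with $b$ blocks, the move of the first block has weight at most $C/b$. If $d\ge3$, the following also hold.*

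1. *If $y$ has $b$ blocks and is not special, the edge entering $y$ by a move of its last entry has weight at least $c/b$. If moreover $d\ge2b$, the load at $y$ is at most $1-c/b$.*
2. *The special multiset $(u+1,u^{d-1})$ receives flow only from $(u^d)$.*
3. *If $y_1=y_2$ and $y$ has at most three blocks, its load is at most $1/2$.*

*Proof.* For $d\le2$, always raise $x_1$. Now let $d\ge3$, put $\varphi(p)=2-p/d$, and let $L$ be a large constant. Let $L(x)=10L$ if the first block is a singleton, and $L(x)=L$ otherwise.

If block $j$ begins at index $p_j$, put $Z=L(x)+\sum_{j\ge2}\varphi(p_j)$ and $w_1=L(x)/Z$. For $j\ge2$ put
$$w_j=\frac{\varphi(p_j)}Z\ \text{ for a singleton},\qquad w_j=\frac{\varphi(p_j+\frac12)}{Z+\varphi(p_j+1)}\ \text{ otherwise}.$$
Move block $j$ with weight $w_j/\Sigma$, where $\Sigma=\sum w_j$. In the estimates below, implied constants do not depend on $L$.

The difference $1-\Sigma$ is a sum of at most $Z$ terms of size $O(1/(dZ)+Z^{-2})$. A move that leaves the first block intact changes $O(1)$ of these terms arbitrarily. It changes each of the others by $O(1/Z)$ times this bound. So it changes $\Sigma$ by $O(1/(dZ)+Z^{-2})$.

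For each block of $y$, compare the leaving edge with the entering edge, which raised the last entry $p'$ of that block. Let the block have index $j\ge2$ and length $\ell$. Put $Z_1=Z(y)+\varphi(p')1_{\ell\ge2}$. Before division by $\Sigma$, the entering weight is $\varphi(p')/Z_1$. The exception is when undoing the move merges this entry with the next block; then it is $\varphi(p'+\frac12)/Z_1$.

For a singleton with no merger, the entering and leaving weights are equal. In every other case the entering weight, after division by $\Sigma$, is smaller than the leaving one by at least
$$\frac{\ell}{10dZ}-\frac{C_1}{Z^3}. \tag{15}$$

Suppose first that the first block of $y$ is not a singleton. Its entering edge has weight $O(1/Z)$, and its leaving edge has weight at least $L/(2Z)$. So the load is at most $1-L/(4Z)$.

Suppose next that it is a singleton. If undoing its move causes no merger, its two edges have equal weight. If there is a merger, compare the odds against moving the first block. Since $Zw_j\in[\frac12,2]$ for $j\ge2$, these odds are at least $(b-2)/(2L)$ before the move and at most $(b-1)/(5L)$ at $y$. So the entering edge is no heavier than the leaving one, unless $b=2$, in which case $y$ is special.

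For nonspecial $y$ with singleton first block, it remains to sum (15). If $d\ge2b$, the lengths $\ell$ add up to at least $d/2$, and the sum is at least $1/(40Z)$. If $d<2b$, then $d<2Z$, so each term (15) is positive.

Finally, the special multiset has a second entering edge, from $(u+1,u^{d-2},u-1)$. Transfer the weight of this edge to the move of the middle block. The new target has $y_1=y_2$ and at most three blocks. Every edge entering such a multiset has weight $O(1/L)$, even after the transfer. This gives parts 2 and 3. The remaining weight bounds are immediate from the definition. ∎

*Proof of Lemma 5.2.* Apply Lemma A.1 to the parts in $[j,j')$. If there are none, raise the largest part below $j$. This last rule is injective. Its targets have no part in $[j,j')$, or the single part $j$, and so receive nothing from moves within $[j,j')$.

A move from $j'-1$ to $j'$ is a move of the first block, which accounts for the term $C/(b+1)$. If $j$ is a part of $y$, the entering edge from $j-1$ is absent. Part 1 of Lemma A.1 now gives the saving $c/b$, unless the parts of $y$ in $[j,j')$ form a special multiset.

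To treat that case, suppose the parts of $x$ in $[j,j')$ are $(u^d)$ with $d\ge3$. Divert $1/16$ of its flow as follows. If $x$ has a part below $j$, raise its smallest part. Otherwise, if it has a part in $[j',n)$, raise the smallest such part. Each of these two rules is at most two-to-one, and part 3 of Lemma A.1 leaves room at their targets. The special target saves $1/16$ unless neither rule applies, and then it is stiff. ∎

## Appendix B. Tools from probability and matching theory

**Lemma B.1.** *Let $\Lambda_i$ be independent variables, all standard logistic or all standard exponential. Let $g$ be a $\{0,1\}$-valued function that is constant on the cells of a finite polyhedral decomposition. Put $p=\mathbf Eg$ and*
$$\mathcal I=\sum_i\int|\partial_ig|\,d\mathbf P,\qquad \mathcal I'=\sum_i\int(1+|\Lambda_i|)|\partial_ig|\,d\mathbf P,$$
*with distributional derivatives. Then $p(1-p)\le C\mathcal I$ and $p\log(1/p)\le C\mathcal I'$. If changing any one coordinate changes $\psi$ by at most $\epsilon$, then $|\operatorname{Cov}(g,\psi)|\le C\epsilon\mathcal I$.*

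*Proof.* In one variable, let $t$ be the jump nearest to $0$. The rarer value of $g$ has probability at most $2e^{-|t|}$, and the density at $t$ is $\asymp e^{-|t|}$. This gives the first two inequalities in dimension one. They extend to products by subadditivity of variance and entropy [Le]. The martingale decomposition of the covariance bounds it by $\epsilon\sum_i\mathbf E|g-\mathbf E_ig|$, which gives the third. ∎

**Lemma B.2.** *For a small absolute $c_0>0$, a uniformly random partition of $k=s^2$ has the following properties as $k\to\infty$.*

1. *It has fewer than $c_0s$ distinct parts with probability at most $e^{-cs}$.*
2. *It fails to be nice with probability at most $\exp(-c\log^As)$.*
3. *It is rich with probability $1-o(1)$, and its first part takes each value with probability $o(1)$.*

*Proof.* By Fristedt [Fr], the multiplicities are independent geometric variables with ratios $e^{-\pi i/\sqrt{6k}}$, conditioned on an event of probability $\asymp k^{-3/4}$. Chernoff bounds give parts 1 and 2; for $j<\sqrt s$ use $\lambda_j'\ge\lambda'_{\sqrt s}$.

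Define $t$ by $e^{-\pi t/\sqrt{6k}}=k^{-3/8}$. The same bounds show that with probability $1-o(1)$ the partition contains a square of side $cs$ and has at least $ck^{1/8}$ parts above $t$. The Hardy–Ramanujan formula gives $p(k-i)/p(k)\le Ce^{-\pi i/\sqrt{6k}}$ for the partition function. So each part above $t$ occurs with probability $O(k^{-3/8})$, and some such part is repeated with probability $O(k^{-1/4})$. ∎

**Theorem B.3** (Edmonds [Ed]). *For two matroids on a finite set $\mathcal C$, the largest common independent set has size $\min_U(\operatorname{rk}_1U+\operatorname{rk}_2(\mathcal C\setminus U))$. The intersection of their base polytopes is the convex hull of their common bases.*
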